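\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dee}{\mathbb{D}}
\newcommand{\pro}{\mathbb{P}^1}
\newcommand{\jul}{\boldsymbol{{\sf J}}}
\newcommand{\g}{\boldsymbol{g}}
\newcommand{\ii}{\boldsymbol{i}}
\newcommand{\jj}{\boldsymbol{j}}
\newcommand{\Rat}{{\sf Rat}}
\newcommand{\Par}{\mathscr{R}}
\newcommand{\Db}{\overline{D}}
\newcommand{\one}{\boldsymbol{1}}

\begin{document}

\title[Julia sets with non-empty interior]{Julia sets of typical rational semigroups\\
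have interior above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inverse branches of a finitely generated rational semigroup determine an exponent $\delta$, which is
the zero of the pressure when the semigroup is expanding. We fix the number and the degrees of the
generators and prove that, on an open subset of full measure of the region $\delta>2$, the Julia set has
non-empty interior. No hyperbolicity, separation or transversality is assumed. This yields a dichotomy of
Palis type: the Julia set of almost every expanding semigroup either has dimension less than $2$ or is the
closure of its interior. The proof gives the same threshold for holomorphic families of iterated function
systems, including typical planar self-similar sets with at least four maps. Its main tool is a multilinear
estimate that improves itself on iteration and turns decay in $L^2$ into uniform decay.
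\end{abstract}
\maketitle

\section{Introduction and Statement of Results}\label{S:intro}

Let $S$ be the semigroup generated, under composition, by non-constant rational maps $g_1,\dots,g_N$. Its
{\em Julia set} consists of the points of $\pro$ that have no neighbourhood on which $S$ is normal. For one
generator, this set is either $\pro$ or nowhere dense. Hinkkanen and Martin \cite{HM} noticed at the
outset of the theory that this fails for two: the Julia set of $\langle z^2, z^2/a\rangle$, $|a|>1$, is an
annulus. We shall show that interior points are the rule, once the semigroup has enough inverse branches.

Fix $N\geq 2$ and positive integers $d_1,\dots,d_N$ with $d_1\geq 2$, and put
\[
 \Par\,:=\,\Rat_{d_1}\times\dots\times\Rat_{d_N},
\]
where $\Rat_d$ is the manifold of rational maps of degree $d$. ``Almost every'' refers to Lebesgue measure
in charts. For $\g=(g_1,\dots,g_N)\in\Par$, let $\jul(\g)$ be the Julia set of the semigroup generated by
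$\g$. For a word $w=(j_1,\dots,j_n)$ write $g_w:=g_{j_1}\circ\dots\circ g_{j_n}$. Following Bharali and
Sridharan \cite{BS}, we regard $\g$ as the correspondence $\varGamma=\sum_j{\sf graph}(g_j)$, so that
inverse branches belonging to different words are counted separately.

\begin{definition}\label{D:system}
A {\em system} is a finite list $\Phi=(\phi_i)$ of univalent maps of the unit disc $\dee$ onto relatively
compact subsets of $\dee$. For a word $u=(i_1,\dots,i_n)$ put $\phi_u:=\phi_{i_1}\circ\dots\circ\phi_{i_n}$.
The {\em attractor} of $\Phi$ is $\bigcap_n\bigcup_{|u|=n}\phi_u(\dee)$, and $s(\Phi)$ is the number $s\geq 0$ for which
\[
 \lim_{n\to\infty}\frac1n\log\sum\nolimits_{|u|=n}|\phi_u'(0)|^s\,=\,0.
\]
\end{definition}

\begin{definition}\label{D:delta}
A {\em branch system} for $\g$ consists of a domain $W\subset\pro$ biholomorphic to $\dee$ and finitely many
distinct pairs $(w_i,\phi_i)$, where the $w_i$ are words of a common length, $\phi_i:W\to W$ is holomorphic,
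$g_{w_i}\circ\phi_i={\rm id}$ and $\phi_i(W)\Subset W$. A Riemann map turns it into a system $\Phi$. We set
\[
 \delta(\g)\,:=\,\sup\{s(\Phi):\Phi\text{ is a branch system for }\g\}.
\]
\end{definition}

After $W$ is shrunk slightly, a branch system persists under perturbation of $\g$. Hence $\{\delta>2\}$ is open
in $\Par$. When the semigroup is expanding in the sense of \cite{Su}, $\delta(\g)$ is its Bowen parameter (see
Section~\ref{S:cor}), and Sumi proved that $\dim_H\jul(\g)\leq\delta(\g)$. In that case the Julia set can have
interior only if $\delta(\g)\geq2$.
\smallskip

\noindent{\bf Question.} Does $\delta(\g)>2$ force $\jul(\g)$ to have interior?
\smallskip

It cannot do so for every $\g$: the tuple $(z^2,z^2,z^2)$ has $\delta=\log6/\log2$, and its Julia set is a
circle. Our main theorem says that the exceptions are negligible, in measure and in topology.

\begin{theorem}\label{T:main}
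The set $\{\delta>2\}\subset\Par$ has an open subset $\mathscr{O}$ of full measure such that, for every
$\g\in\mathscr{O}$:
\begin{itemize}
 \item[$a)$] there is a disc that is contained in $\jul(\g')$ for all $\g'$ near $\g$;
 \item[$b)$] $\jul(\g)$ is the closure of its interior.
\end{itemize}
\end{theorem}

The generators may have critical points on the Julia set, and all but one of them may have degree $1$. For
expanding semigroups, which form an open subset of $\Par$, the threshold is sharp.

\begin{theorem}\label{T:dich}
The expanding tuples have an open subset of full measure on which one of the following holds:
\begin{itemize}
 \item[$a)$] $\delta(\g)<2$, and $\dim_H\jul(\g)<2$;
 \item[$b)$] $\delta(\g)>2$, and $\jul(\g)$ is the closure of its interior.
\end{itemize}
\end{theorem}

In \cite{BS}, the dimension of $\jul(\g)$ is bounded from below in terms of the degrees of the generators and
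the size of their derivatives. The same data detect interior.

\begin{corollary}\label{C:degree}
Let $M(\g)$ be the largest value taken on $\jul(\g)$ by the spherical derivatives $\|g_j'\|$. For almost
every $\g\in\Par$ with $d_1+\dots+d_N>M(\g)^2$, the set $\jul(\g)$ has non-empty interior.
\end{corollary}

For instance, almost every $N$-tuple of maps of degree $d$ close to $z^d$ has a Julia set with interior if
$N>d$, while none has if $N<d$. Here $\delta$ is close to $\log(Nd)/\log d$.

Theorem~\ref{T:main} is deduced from a theorem about systems. We say that $\Phi$ has the {\em covering
property} if there are a disc $B\Subset\dee$ and finitely many non-empty words $u$ with
$\overline{B}\subset\bigcup_u\phi_u(B)$. This property is stable under perturbation, and it implies that $B$ lies in
the attractor. We say that $\Phi$ is {\em exponentially separated} if, for some $c>0$, any two distinct words
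$u,v$ of the same length $n$ satisfy $\sup_{|z|\leq1/2}|\phi_u-\phi_v|\geq c^n$. The {\em multiplier} of $\phi_u$ is
its derivative at its fixed point.

\begin{theorem}\label{T:ifs}
Let $\Phi^\lambda$ be a system that depends holomorphically on a point $\lambda$ of a domain in $\C^k$. Assume:
\begin{itemize}
 \item[(H1)] for almost every $\lambda$, the system is exponentially separated and its maps have no common fixed point;
 \item[(H2)] the multipliers of four of the maps have linearly independent differentials at some parameter.
\end{itemize}
Then $\Phi^\lambda$ has the covering property for almost every $\lambda$ with $s(\Phi^\lambda)>2$.
\end{theorem}

\begin{corollary}\label{C:selfsim}
Let $m\geq4$. For almost every $(a_i,b_i)_{i\leq m}\in(\dee\times\C)^m$ with $\sum|a_i|^2>1$, the self-similar set
generated by the maps $z\mapsto a_iz+b_i$ has non-empty interior.
\end{corollary}

We now compare these statements with earlier work.
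\begin{itemize}
 \item Sumi and Urba\'nski \cite{SU2} considered families of expanding semigroups that satisfy a
 transversality condition. They proved that the Julia set has positive area for almost every parameter with
 $\delta>2$. Feng and Rapaport \cite{FR} determined the dimension of attractors of exponentially separated
 holomorphic systems. Neither conclusion gives interior. Even a self-similar set in the plane can have positive
 area and empty interior \cite{CJPPS}; for the history of this problem, see \cite{PSo}.
 \item Sobolev estimates, as developed by Peres and Schlag \cite{PS}, give interior for typical parameters once the
 dimension exceeds {\em twice} that of the ambient space. The theorem of Feng and Feng \cite{FF} on typical
 self-affine sets likewise asks, for planar similarities, that $\sum|a_i|^4>1$.
 \item The alternative between small dimension and interior was proposed by Palis \cite{Pa} for differences of
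 Cantor sets. Moreira and Yoccoz \cite{MY} proved it for an open and dense set of pairs of regular Cantor sets.
 Their proof uses an unbounded number of independent local perturbations, which a finite-dimensional family such
 as $\Par$ does not provide.
\end{itemize}

The new ingredient is Lemma~\ref{L:boot}. Suppose that the approximate density of a self-conformal measure
misbehaves at depth $t$ on a set of area $\eta$. Changes of the parameter too small to affect this set still
move its copies in different cylinders of depth $t$, and three suitably placed copies move independently. It
follows that at depth $5t/2$ the bad set has area about $\eta^3$. Since $3>5/2$, the exponent improves.
After finitely many repetitions the bad set is too small to be non-empty.

Several ideas are borrowed. The separation of a sum into its few largest terms and a multilinear remainder is
modelled on Bourgain and Guth \cite{BG}. The $L^2$ estimates follow Solomyak \cite{So} and Peres--Schlag
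\cite{PS}. The way we verify exponential separation adapts a criterion of B\'ar\'any, Kolossv\'ary and
Troscheit \cite{BKT}. The covering property is the usual mechanism behind blenders; see \cite{Du}. The one deep
theorem used in the proofs of Theorems~\ref{T:main} and \ref{T:ifs} is that of \cite{FR}.

\section{Technical Preliminaries}\label{S:prelims}

\subsection{Holomorphic families of systems}\label{SS:fam}
Theorem~\ref{T:ifs} is local in the parameter. So we fix a ball $\Lambda\subset\C^k$ and assume that the family is
defined on a larger ball, on which $\phi_i(\dee)\subset D(0;R)$ for a fixed $R\in(1/2,1)$. Put
$D:=D(0;(1+R)/2)$. We usually omit $\lambda$ from the notation. The symbol $\partial$ denotes the differential with
respect to $\lambda$, and $|X|$ is the Lebesgue measure or the cardinality of $X$, according to context. For an infinite
word $\omega$ let $\pi_\omega(\lambda):=\lim_n\phi_{\omega_1\dots\omega_n}(0)$.

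By the Schwarz lemma, $|\phi_u'|$ decays exponentially in $|u|$ on $\Db$, and it decays at most exponentially. By
Koebe's theorem,
\begin{equation}\label{E:koebe}
 |\phi_u(z)-\phi_u(z')|\,\asymp\,|\phi_u'(x)|\,|z-z'|\qquad(x,z,z'\in\Db),
\end{equation}
uniformly in $u$ and $\lambda$. The functions $\pi_\omega$ and $\phi_u(z)$ are bounded, so their derivatives of
order at most $2$ in $\lambda$ are uniformly bounded on $\Lambda$. The gradient estimate for pluriharmonic functions
shows that $\partial\log\phi_u'(z)=O(|u|)$. It also shows, by \eqref{E:koebe}, that this quantity changes by $O(1)$
when $z$ is replaced by another point of $\Db$, or by one of the functions $\pi_\omega$, $\phi_v(z)$. Thus, on $\Db$,
\begin{equation}\label{E:add}
 \partial\log\phi_{uv}'\,=\,\partial\log\phi_u'+\partial\log\phi_v'+O(1).
\end{equation}
A {\em subsystem} is a finite set of maps $\phi_u$, regarded as a new family of systems. If a subsystem has
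the covering property, so has $\Phi$.

\subsection{Self-conformal measures}
Let $p$ be a positive probability vector indexed by the maps of $\Phi$. The self-conformal measure $\mu_p$ is the
image of $p^{\mathbb{N}}$ under $\omega\mapsto\pi_\omega$. With $\sigma$ denoting the shift, put
\[
 H(p):=-\sum p_i\log p_i,\qquad
 \chi_p(\lambda):=-\int\log|\phi_{\omega_1}'(\pi_{\sigma\omega})|\,dp^{\mathbb{N}}(\omega).
\]
The function $\chi_p$ is pluriharmonic. The measure $\mu_p$ is exact dimensional \cite{FH}.

\begin{result}[Feng--Rapaport, {\cite[Corollary~1.6]{FR}}]\label{R:FR}
Let $\Phi$ be an exponentially separated system with $|\phi_i'|<1$ on $\Db$. Suppose that its maps have no common
fixed point and that some $\phi_u$ has a non-real multiplier. Then $\dim\mu_p=\min\{2,H(p)/\chi_p\}$.
\end{result}

We use it in the following form.

\begin{lemma}\label{L:typical}
Suppose that $\dim\mu_p=2$ at the parameter $\lambda$, and let $\lambda'\in\Lambda$. There are sets $\mathcal{W}_n$ of words of
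length $n$, with $|\mathcal{W}_n|=e^{nH(p)+o(n)}$, such that, uniformly for $w\in\mathcal{W}_n$:
\begin{itemize}
 \item[$a)$] $|\phi_w'|=e^{-n\chi_p+o(n)}$ on $\Db$, both at $\lambda$ and at $\lambda'$;
 \item[$b)$] at $\lambda$, the set $\phi_w(\Db)$ meets at most $e^{n(H(p)-2\chi_p)+o(n)}$ of the sets
 $\phi_v(\Db)$, $v\in\mathcal{W}_n$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $\eps>0$ and let $n$ be large. By the ergodic theorem and exact dimensionality, there is a set of $\omega$ of measure
at least $1/2$ with the following properties. The prefix $w$ of length $n$ has weight $e^{-nH(p)\pm\eps n}$; it satisfies $(a)$ with
error $\eps n$; and the disc of radius $e^{-n(\chi_p-2\eps)}$ about $\pi_\omega$ has $\mu_p$-measure at most
$e^{-n(2\chi_p-5\eps)}$. Let $\mathcal{W}_n$ be the set of these prefixes. The disc contains every
$\phi_v(\Db)$, $v\in\mathcal{W}_n$, that meets $\phi_w(\Db)$, so its measure is at least the total weight of these $v$.
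Now let $\eps$ tend to $0$ slowly with $n$.
\end{proof}

\subsection{Small values and small gradients}
The next lemma says that where a holomorphic function is small, its gradient is seldom equally small.

\begin{lemma}\label{L:sublevel}
Let $\mathscr{F}$ be a compact family of holomorphic functions on $\Lambda$ with $0\notin\mathscr{F}$, and let
$B_0\Subset\Lambda$ be a ball. There is $\kappa>0$ such that, for every ball $B$ with $2B\subset B_0$, all
sufficiently small $\eta>0$ and all $f\in\mathscr{F}$,
\[
 \big|\{\lambda\in B:|f|+|\partial f|\leq\eta\}\big|\,\leq\,C\eta^\kappa\,\big|\{\lambda\in2B:|f|\leq2\eta\}\big|,
\]
with $C$ independent of $f$ and $\eta$.
\end{lemma}
\begin{proof}
Only those $f$ matter that take a small value on $\overline{B}_0$, so we may assume that $\mathscr{F}$ contains no
constant. For $\lambda\in B_0$ let $G(\lambda,s)$ be the maximum of $|\partial f|$ on the closed ball of radius $s$ about
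$\lambda$. Fix a small $s_0$. By compactness, $G(\lambda,s_0)$ and $G(\lambda,2s_0)$ are bounded away from $0$ and $\infty$.
As $\log G$ is a convex function of $\log s$, there is $m\geq1$, independent of $f$ and $\lambda$, with
\begin{equation}\label{E:doubling}
 G(\lambda,s')\,\leq\,(s'/s)^m\,G(\lambda,s)\qquad(0<s\leq s'\leq s_0).
\end{equation}

Let $X$ be the set on the left of the asserted inequality, and let $\vartheta:=1/(m+2)$. For $\lambda\in X$ choose
$s=s(\lambda)$ with $G(\lambda,s)=\eta^{1-\vartheta}$. By \eqref{E:doubling}, $s\leq C\eta^{(1-\vartheta)/m}$. Hence, for small
$\eta$, the ball $B(\lambda,s)$ lies in $2B$, and on it $|f|\leq\eta+s\eta^{1-\vartheta}\leq2\eta$.

Let $\lambda^*$ be a point where the maximum $G(\lambda,s)$ is attained. The plurisubharmonic function
\[
 \psi:=(1+m\log13)^{-1}\log\big(|\partial f|/\eta^{1-\vartheta}\big)
\]
vanishes at $\lambda^*$ and is less than $1$ on $B(\lambda^*,12s)$. For such a function, the mean of $e^{-\psi}$ over
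$B(\lambda^*,6s)$ is bounded by a constant depending only on $k$ \cite[Theorem~4.4.5]{Ho}. On $X$ we have
$e^{-\psi}\geq\eta^{-\kappa}$, where $\kappa:=\vartheta/(1+m\log13)$. So $|X\cap B(\lambda,5s)|\leq C\eta^\kappa|B(\lambda,s)|$.
Vitali's covering lemma completes the proof.
\end{proof}

\section{Essential lemmas on densities}\label{S:ess}

This section is devoted to the following proposition. In Section~\ref{S:ifs} we shall apply it to a subsystem.

\begin{proposition}\label{P:key}
For each $K>1$ there is $Q_0$ with the following property. Let $(\theta_i)_{i\in I}$ be a family of systems as in
subsection~\ref{SS:fam}, let $Q\geq Q_0$ and $0<r\leq1/Q$. Suppose that, at a parameter $\lambda_0$:
\begin{itemize}
 \item[$a)$] $r/K<|\theta_i'|<Kr$ on $\Db$, and $|I|r^2\geq Q/K$;
 \item[$b)$] no point lies in more than $Q$ of the sets $\theta_i(\Db)$;
 \item[$c)$] if $\omega^1,\dots,\omega^j$ have distinct first letters and $\pi_{\omega^1}=\dots=\pi_{\omega^j}$, then the
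 span of the vectors $\partial(\pi_{\omega^a}-\pi_{\omega^1})$ has dimension at least $1$ when $j=2$, and at least $2$ when $j=4$.
\end{itemize}
Then, for almost every $\lambda$ near $\lambda_0$, the self-conformal measure with equal weights has a continuous
density, and the system has the covering property.
\end{proposition}

Throughout the section, $A$ denotes constants that depend {\em only on $K$}. The letter $C$ denotes constants that
may depend on all the data, but not on the lengths of the words involved.

Choose a ball $B$ about $\lambda_0$ such that $(a)$ and $(b)$ hold on $4B$. On $3B$, the value and the differential of
$\lambda\mapsto\theta_u(z)$, $z\in\Db$, are as close as we please to those of $\pi_\omega$ at $\lambda_0$, provided that $B$ is
small, $u$ is long, and $\omega$ begins with $u$. Since the space of infinite words is compact, $(c)$ lets us
choose $B$, $c>0$ and $i_0$ so that the following holds for words of length at least $i_0$ with distinct first letters.
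\begin{itemize}
 \item[(T2)] Suppose that $\theta_u(D)$ meets $\theta_v(D)$ for some $\lambda\in3B$. Then there is a coordinate of $\lambda$ with
 respect to which $\theta_u(z)-\theta_v(z')$ is injective and has derivative of modulus at least $c$. This holds on
 all of $3B$ and for all $z,z'\in\Db$.
 \item[(T4)] Suppose that $\theta_{u_1}(D),\dots,\theta_{u_4}(D)$ have a common point for some $\lambda\in3B$. Then, after
 renumbering, there are two coordinates of $\lambda$ with respect to which
 \[
  \big(\theta_{u_2}(z_2)-\theta_{u_1}(z_1),\ \theta_{u_3}(z_3)-\theta_{u_1}(z_1)\big)
 \]
 is injective and has Jacobian determinant of modulus at least $c$. This holds on all of $3B$ and for all $z_a\in\Db$.
\end{itemize}
In both cases injectivity holds because the derivative stays close to a fixed invertible matrix on a convex set.

For a function $F$ that vanishes outside $D$, let $\theta_{u*}F:=(F/|\theta_u'|^2)\circ\theta_u^{-1}$, extended by zero, and set
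\[
 LF\,:=\,|I|^{-1}\sum\nolimits_{i\in I}\theta_{i*}F.
\]
The operator $L$ is positive and preserves integrals. By $(a)$, each weight $|I|^{-1}|\theta_i'|^{-2}$ is at most
$K^3/Q$. By $(b)$, a point lies in at most $Q^n$ sets $\theta_u(D)$ with $|u|=n$. Hence
\begin{equation}\label{E:trivial}
 \|L^nF\|_\infty\leq K^{3n}\|F\|_\infty\qquad\text{and}\qquad|I|r^2\leq K^2Q,
\end{equation}
the latter by comparing areas. We call $F(\lambda,z)$ {\em admissible} if it is real, smooth on $4B\times\C$,
vanishes for $z$ outside a fixed compact subset of $D$, and satisfies $\int F(\lambda,z)\,dz=0$ for every $\lambda$.
Integrals over $\C$ are taken with respect to area.

\begin{lemma}\label{L:L2}
If $F$ is admissible, then $\int_B\|L^nF\|_2^2\,d\lambda\leq C(n+1)^2(K^3/Q)^n$.
\end{lemma}
\begin{proof}
Let $\zeta\geq0$ be smooth, equal to $1$ on $B$ and supported in $2B$. For words $u,v$ of length $n$ put
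$J_{uv}:=\iint\zeta\cdot\theta_{u*}F\cdot\theta_{v*}F\,dy\,d\lambda$. Write $u=w\tilde u$ and $v=w\tilde v$, where $w$ is the longest
common prefix, and let $i:=|w|$. We claim that
\begin{equation}\label{E:pair}
 |J_{uv}|\,\leq\,C(i+1)(K/r)^{2i}(Kr)^{n-i}.
\end{equation}
If $n-i$ is bounded, this follows from the Cauchy--Schwarz inequality. So let $n-i$ be large, and put
$f:=\theta_{\tilde u}(z)-\theta_{\tilde v}(z')$. Either $J_{uv}=0$, or (T2) applies to $\tilde u,\tilde v$ with, say, the coordinate
$\lambda_1$. We have
\[
 J_{uv}=\iint\zeta(\lambda)F(\lambda,z)F(\lambda,z')\,|\theta_v'(z')|^{-2}\,dz\,d\lambda,
\]
where $z'$ is determined by $f=0$. Fix $z$ and $\lambda_2,\dots,\lambda_k$, and use $z'$ in place of $\lambda_1$ as the variable of
integration. The inner integral becomes
\[
 \int\frac{\zeta(\lambda)\,F(\lambda,z)\,F(\lambda,z')}{|\theta_w'(\theta_{\tilde u}(z))|^2\,|\partial f/\partial\lambda_1|^2}\,dz',
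 \qquad\lambda_1=\lambda_1(z').
\]
Suppose that the integrand is non-zero at some $z_0'$. As $|d\lambda_1/dz'|\leq C(Kr)^{n-i}$, the function $\lambda_1(z')$ is
then defined on all of $D$ and varies by $O((Kr)^{n-i})$. So does $\partial f/\partial\lambda_1$. Freeze these two
quantities at their values at $z_0'$. Since the logarithmic derivative of $\theta_w'$ in $\lambda$ is $O(i+1)$, this changes the integrand by at most the
right-hand side of \eqref{E:pair}. The frozen integral vanishes, because $F$ has mean zero in $z'$. This proves \eqref{E:pair}.

The proportion of pairs $(u,v)$ with a given $i$ is at most $|I|^{-i}\leq(Kr^2/Q)^i$, and $Kr\leq K^3/Q$.
Summing over $i$ gives the lemma.
\end{proof}

Put $A_0:=2K^4$ and $\varrho_j:=(r/3A_0)^j$. For $i\in I$ let $L^j_i$ be the part of $L^j$ contributed by the
words that begin with $i$.

\begin{lemma}\label{L:multi}
Let $j\geq i_0$, let $P\subset3B$ be a ball of radius $\varrho_j$, and let $Z\subset D$ be a Borel set. Then
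\[
 \sum_{i_1,\dots,i_4\ {\rm distinct}}\ \int_P\int\prod_{a=1}^4L^j_{i_a}\one_Z\;dy\,d\lambda\,\leq\,CA^j\,|Z|^3\,|P|.
\]
\end{lemma}
\begin{proof}
Call words $u_1,\dots,u_4$ of length $j$ with distinct first letters {\em relevant} if the sets $\theta_{u_a}(D)$ have a
common point for some $\lambda\in P$. At the centre of $P$, these sets then lie within $C(Kr)^j$ of one another. Each
has area at least $(r/K)^{2j}|D|$, and no point is covered more than $Q^j$ times. Given $u_1$, there are therefore at most
$CA^jQ^j$ choices for each other word. By \eqref{E:trivial}, there are at most $CA^jQ^{4j}r^{-2j}$ relevant quadruples.

Fix one, and let $\lambda_1,\lambda_2$ be the coordinates given by (T4). With the other coordinates fixed, the map
\[
 (\lambda_1,\lambda_2,y)\longmapsto\big(\theta_{u_1}^{-1}(y),\theta_{u_2}^{-1}(y),\theta_{u_3}^{-1}(y)\big)\in D^3
\]
is injective where it is defined, and its complex Jacobian has modulus at least $c(Kr)^{-3j}$. So the preimage of
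$Z^3$ has measure at most $C(Kr)^{6j}|Z|^3$. Integrating over the other coordinates, we find that the
$(\lambda,y)\in P\times\C$ with $y\in\bigcap_a\theta_{u_a}(Z)$ form a set of measure at most
\[
 C\varrho_j^{-4}|P|\,(Kr)^{6j}|Z|^3\,\leq\,CA^jr^{2j}|Z|^3|P|.
\]
The product of the four weights is at most $(K^3/Q)^{4j}$. Multiply the three bounds.
\end{proof}

Fix an admissible $F$. For $s>0$, let $\mathcal{P}(s)$ be the following statement. There are $\gamma>0$ and
functions $R_n(\lambda,y)\geq0$ on $3B\times\C$, vanishing for $y$ outside a fixed compact subset of $D$, such that:
\begin{itemize}
 \item[(i)] $R_n\leq CK^{3n}$, and $R_n$ is Lipschitz in $(\lambda,y)$ with constant $C(A_0/r)^n$;
 \item[(ii)] $|L^nF|\leq R_n+Ce^{-\gamma n}\sum_{0\leq m\leq n}L^m\one_D$;
 \item[(iii)] for almost every $\lambda\in B$, $\int R_n(\lambda,y)\,dy=O(e^{-sn})$.
\end{itemize}

\begin{lemma}\label{L:boot}
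If $Q_0$ is large enough in terms of $K$, then $\mathcal{P}(s)$ holds for every $s$.
\end{lemma}
\begin{proof}
The derivatives of $\theta_u^{-1}(y)$ with respect to $\lambda$ and $y$ are $O((K/r)^{|u|})$. It follows that
\begin{equation}\label{E:lip}
 {\rm Lip}(L^mG)\,\leq\,C(K^4/r)^m\big({\rm Lip}(G)+(m+1)\|G\|_\infty\big)
\end{equation}
for every $G(\lambda,y)$ that vanishes for $y$ outside a compact subset of $D$. Thus $R_n:=|L^nF|$ satisfies (i) and (ii). By
Lemma~\ref{L:L2} and the Borel--Cantelli lemma, it satisfies (iii) with $s_0:=\frac14\log Q$ if $Q_0$ is large.
It now suffices to show that $\mathcal{P}(s)$ implies $\mathcal{P}(11s/10)$ for $s\geq s_0$.

Let $(R_n)$ be given by $\mathcal{P}(s)$. For each $n$, put $t:=\lfloor2n/5\rfloor$ and
\[
 G:=(R_t-e^{-t})_+,\qquad\widetilde R_n:=(L^{n-t}G-2e^{-t})_+.
\]
Then $\widetilde R_n$ satisfies (i), by \eqref{E:trivial} and \eqref{E:lip}. Applying $L^{n-t}$ to the inequality (ii) for
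$R_t$, we see that $\widetilde R_n$ satisfies (ii) with a smaller $\gamma$. It remains to prove (iii). Fix $C_1$, and let
\[
 X:=\Big\{\lambda\in B:\int R_m(\lambda,y)\,dy\leq C_1e^{-sm}\ \text{ for all }m\Big\}.
\]
As $C_1\to\infty$, these sets exhaust almost all of $B$. From now on $n$ is large.
\smallskip

\noindent{\bf Step 1.} {\em The multilinear part.} For $t\leq j\leq n-t$, put
$T_j:=\sum\prod_{a=1}^4L^j_{i_a}G$, the sum being over distinct $i_1,\dots,i_4$. Cover $X$, with bounded overlap, by balls
$P$ of radius $\varrho_j$ with centres $\lambda_P\in X$. By (i), $R_t(\cdot,y)$ varies by at most $C3^{-t}\leq e^{-t}/2$
on $P$. Hence, for {\em every} $\lambda\in P$, the function $G(\lambda,\cdot)$ vanishes outside the one set
\[
 Z_P:=\{y:R_t(\lambda_P,y)>e^{-t}/2\},\qquad|Z_P|\leq2C_1e^{-(s-1)t}.
\]
So $G\leq CK^{3t}\one_{Z_P}$ over $P$, and Lemma~\ref{L:multi} gives
\begin{equation}\label{E:T}
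 \int_X\int T_j\,dy\,d\lambda\,\leq\,CA^ne^{-3st}.
\end{equation}

\noindent{\bf Step 2.} {\em Removing the largest terms.} At any point, at most $Q$ terms of the sum $L^jG=\sum_iL^j_iG$
are non-zero, and the fourth largest is at most $T_j^{1/4}$. With $q:=3K^3/Q$, we therefore have
\[
 L^jG\,\leq\,q\max_i\,(L^{j-1}G)\circ\theta_i^{-1}+Q\,T_j^{1/4},
\]
where undefined terms are read as $0$. Apply this for $j=n-t,\dots,t+1$. Since $L^tG\leq CK^{6t}$, we get
\[
 L^{n-t}G\,\leq\,Cq^{n-2t}K^{6t}+Y,\qquad
 Y:=Q\sum_{0\leq l<n-2t}q^l\max_{|u|=l}T_{n-t-l}^{1/4}\circ\theta_u^{-1}.
\]
As $n-2t\geq n/5$, the first term is at most $e^{-t}$ if $Q_0$ is large. Consequently
$\widetilde R_n\leq(Y-e^{-t})_+\leq e^{3t}Y^4$. For any $T\geq0$ vanishing outside $D$, \eqref{E:trivial} gives
$\int\max_{|u|=l}T\circ\theta_u^{-1}\leq(K^4Q)^l\int T$. Moreover $q^4K^4Q\leq1$ if $Q_0$ is large. So \eqref{E:T} yields
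\[
 \int_X\int\widetilde R_n\,dy\,d\lambda\,\leq\,CA^ne^{-6sn/5}.
\]
This $A$ depends neither on $s$ nor on $Q$. Choose $Q_0$ so that $s_0>10\log A$. Then
$\sum_ne^{11sn/10}\int\widetilde R_n\,dy$ is finite almost everywhere on $X$, which proves (iii).
\end{proof}

\begin{proof}[The proof of Proposition~\ref{P:key}]
A non-negative Lipschitz function $R$ on $\C$ satisfies $\|R\|_\infty^3\leq{\rm Lip}(R)^2\int R$. So, taking $s$ large in
Lemma~\ref{L:boot}, we obtain for each admissible $F$ a number $\gamma>0$ such that, for almost every $\lambda\in B$,
\begin{equation}\label{E:sup}
 \|L^nF\|_\infty\,\leq\,C(\lambda)\,e^{-\gamma n}\sum\nolimits_{m\leq n}\|L^m\one_D\|_\infty.
\end{equation}
Fix a smooth $F_0\geq0$ with compact support in $D$ and integral $1$ that is positive on $\overline{D(0;R)}$. Then
$L\one_D\leq CF_0$. Apply \eqref{E:sup} to the admissible function $LF_0-F_0$. The numbers
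$M_n:=1+\max_{m\leq n}\|L^mF_0\|_\infty$ satisfy $M_{n+1}\leq(1+C(\lambda)(n+1)e^{-\gamma n})M_n$, so they are bounded.
Hence the right-hand side of \eqref{E:sup} decays exponentially, and $L^nF_0$ converges uniformly to a continuous
function $h$. Since $L^nF_0\,dy$ converges weakly to the self-conformal measure, $h$ is its density.

For each disc $B_*\Subset D$ with rational centre and radius, fix a smooth $F_*\geq0$ with compact support in $B_*$
and integral $1$. Applying \eqref{E:sup} to the countably many functions $F_*-F_0$, we see that, for almost every
$\lambda$, all the sequences $L^nF_*$ converge uniformly to $h$. Choose $B_*$ with $h>0$ on $\overline{B}_*$. For large $n$ we have
$L^nF_*>0$ on $\overline{B}_*$, and so $\overline{B}_*\subset\bigcup_{|u|=n}\theta_u(B_*)$.
\end{proof}

\section{The proof of Theorem~\ref{T:ifs}}\label{S:ifs}

Let $\phi_1,\dots,\phi_4$ be the maps in (H2), let $a_i$ be their multipliers, and put $\ell_i:=-\log|a_i|$ and
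$\xi_i:=\partial\log a_i$. Call $\lambda\in\Lambda$ {\em generic} if, at $\lambda$:
\begin{itemize}
 \item the properties in (H1) hold, and $\xi_1,\dots,\xi_4$ are linearly independent;
 \item every multiplier that is a non-constant function of the parameter is non-real;
 \item fixed points of maps $\phi_u$ that are distinct as functions of the parameter are distinct.
\end{itemize}
Almost every $\lambda$ is generic. Let $E$ be the set of generic $\lambda$ for which $s(\Phi^\lambda)>2$ and the covering
property fails, and suppose that $|E|>0$. After removing a null set, we may assume that every open set that meets $E$
does so in positive measure. We shall find a subsystem that satisfies the hypotheses of Proposition~\ref{P:key} at a
point of $E$. This will be a contradiction.
\medskip

\noindent{\bf Step 1.} {\em A subsystem without persistent coincidences.}
\smallskip

Fix $\lambda_0\in E$. For large $m$ we have $\sum_{|u|=m}\inf_D|\phi_u'|^2>1$ at $\lambda_0$. The probability vector $p$ proportional
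to the terms of this sum satisfies $H(p)>2\chi_p(\lambda_0)$ for the subsystem $(\phi_u)_{|u|=m}$.

We may perturb $p$ so that $\chi_p$ is non-constant on $\Lambda$. Indeed, the integrand defining $\chi_p$ is a sum over $n$ of
exponentially small functions of the first $n$ letters. So $\chi_p(\lambda)$ is real-analytic in $p$ on a neighbourhood of
the closed simplex. At the vertex corresponding to $\phi_1^m$, it is the non-constant function $m\ell_1$.

By the maximum principle there is a generic $\lambda'$ near $\lambda_0$ with $\chi_p(\lambda_0)<\chi_p(\lambda')<H(p)/2$.
By Result~\ref{R:FR}, $\dim\mu_p=2$ at $\lambda'$. Apply Lemma~\ref{L:typical} at $\lambda'$, with $\lambda_0$ as the second
parameter, and select words greedily. We obtain at least $e^{2n\chi_p(\lambda')-o(n)}$ words whose images of $\Db$ are pairwise
disjoint at $\lambda'$. For large $n$ they form a subsystem $\Psi$ with
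\[
 |\Psi|\cdot\min\nolimits_{\psi\in\Psi}\inf\nolimits_D|\psi'|^2\,>\,1\quad\text{at }\lambda_0.
\]
The functions $\pi_\omega-\pi_\tau$, where $\omega,\tau$ are infinite words in $\Psi$ with distinct first letters, form a compact
family $\mathscr{F}$. None of them vanishes at $\lambda'$. Let $\kappa$ be given by Lemma~\ref{L:sublevel} for $\mathscr{F}$ and a ball
about $\lambda_0$.
\medskip

\noindent{\bf Step 2.} {\em A transversal subsystem.}
\smallskip

The maps of $\Psi$ have non-constant multipliers, as the moduli at $\lambda_0$ and $\lambda'$ differ. Their fixed points are
distinct at $\lambda'$. Since $\lambda_0$ is generic, Result~\ref{R:FR} applies to $\Psi$ at $\lambda_0$. With equal weights we have
$H>2\chi$ there. So Lemma~\ref{L:typical} provides $c>0$ with the following property. For every small $\eps>0$ there are
a subsystem $\mathcal{W}$ consisting of $M$ words of equal length in $\Psi$, a number $r\in(0,1)$, and a ball $B$ about
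$\lambda_0$ such that, on $2B$,
\[
 M\geq r^{-2-c},\qquad r^{1+\eps}<|\phi'|<r^{1-\eps}\ \text{ on }\Db\quad(\phi\in\mathcal{W}),
\]
and no point lies in more than $Mr^{2-\eps}$ of the sets $\phi(\Db)$. We fix $\eps$ much smaller than $c$ and $\kappa$.

Let $n$ be large and even. For a word $u$ in $\mathcal{W}$, let $y_u(\lambda)$ be the image under $\phi_u$ of the fixed point of
a chosen map of $\mathcal{W}$. If $|u|=j$, then $\phi_u(D)$ contains a disc of radius comparable to $r^{(1+\eps)j}$ about $y_u$. No point
lies in more than $(Mr^{2-\eps})^j$ of these sets. Comparing areas, we get for $\lambda\in2B$ and $\varrho\geq r^{(1+\eps)j}$:
\begin{equation}\label{E:frost}
 \big|\{(u,v):|u|=|v|=j,\ |y_u-y_v|\leq\varrho\}\big|\,\leq\,CM^{2j}\varrho^2r^{-3\eps j}.
\end{equation}

Say that words $u,v$ of length $n$ {\em collide} at $\lambda$ if $\Delta:=y_u-y_v$ satisfies
$|\Delta|+|\partial\Delta|\leq r^{(1-2\eps)n}$. We count ordered colliding pairs, including those with $u=v$, according to the length $i$ of
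their longest common prefix.

If $i\geq n/2$, remove a common prefix of length $n/2$ and apply \eqref{E:frost} with $j=n/2$ and
$\varrho=Cr^{(1-5\eps)n/2}$. For each $\lambda\in B$, the number of such colliding pairs is at most
\[
 CM^{3n/2}r^{(1-7\eps)n}\,\leq\,CM^{2n}r^{(2+c/2-7\eps)n}.
\]

If $i<n/2$, remove the longest common prefix in the alphabet $\Psi$. This gives $\Delta=Uf$, where $f\in\mathscr{F}$ and $U$ is a
difference quotient of the removed map. By subsection~\ref{SS:fam},
$C^{-1}r^{(1+\eps)i}\leq|U|\leq Cr^{(1-\eps)i}$ and $|\partial\log U|\leq Cn$ on $2B$. So a collision implies that
\[
 |f|+|\partial f|\,\leq\,\eta:=Cn\,r^{(1-2\eps)n-(1+\eps)i}\,\leq\,r^{n/3},
\]
while $|f|\leq2\eta$ implies that $|\Delta|\leq r^{(1-4\eps)n}$. By Lemma~\ref{L:sublevel}, the pair collides on a subset of $B$ of
measure at most
\[
 Cr^{\kappa n/3}\,\big|\{\lambda\in2B:|\Delta|\leq r^{(1-4\eps)n}\}\big|.
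\]
By \eqref{E:frost}, the sum of these measures over all pairs is at most $CM^{2n}r^{(2+\kappa/3-11\eps)n}$.

As $|E\cap B|>0$, for large $n$ there is $\lambda_1\in E\cap B$ at which at most $M^{2n}r^{(2+3\eps)n}$ pairs collide. By
Tur\'an's theorem there is a set $\mathcal{T}$ of at least $r^{-(2+3\eps)n}$ words of which no two collide at $\lambda_1$. If
$\omega$ begins with $u$, then $\pi_\omega-y_u$ and its differential are $O(r^{(1-\eps)n})$ on $B$, which is much less than
$r^{(1-2\eps)n}$. We conclude that there are a ball $B_1$ about $\lambda_1$ and numbers $r_1,c'>0$ such that, on $2B_1$,
\begin{equation}\label{E:transv}
 \inf\nolimits_D|\phi'|\geq r_1\ \ (\phi\in\mathcal{T}),\qquad|\mathcal{T}|\,r_1^2>1,\qquad
 |\pi_\omega-\pi_\tau|+|\partial(\pi_\omega-\pi_\tau)|\geq c',
\end{equation}
the last for all infinite words $\omega,\tau$ in $\mathcal{T}$ with distinct first letters.
\medskip

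\noindent{\bf Step 3.} {\em Maps of equal size that respond differently to the parameter.}
\smallskip

Choose $b$ with $-\log r_1<b<\frac12\log|\mathcal{T}|$, and put $\rho=\rho_n:=e^{-bn}$. Fix distinct numbers
$\alpha_1,\alpha_2,\ldots\in(0,1)$ so small that $\alpha_j(\ell_2+\ell_3+\ell_4)<b+\log r_1$ on $B_1$. Let $z_1$ be the fixed point of $\phi_1$.
For a word $w$ of length $n$ in $\mathcal{T}$ and for $\alpha=\alpha_j$, put
\[
 \phi_{w,\alpha}:=\phi_w\circ\phi_2^{\lfloor\alpha n\rfloor}\circ\phi_3^{\lfloor\alpha^2n\rfloor}\circ\phi_4^{\lfloor\alpha^3n\rfloor},
 \qquad y_{w,\alpha}:=\phi_{w,\alpha}(z_1),
\]
\[
 I_n(\alpha,\lambda):=\rho^{-2}|\mathcal{T}|^{-2n}\,\big|\{(w,v):|y_{w,\alpha}-y_{v,\alpha}|\leq2\rho\}\big|.
\]
Then $\int_{B_1}I_n(\alpha,\lambda)\,d\lambda$ is bounded independently of $n$ and $\alpha$. To see this, let $w,v$ have a longest
common prefix of length $i$. If $n-i$ exceeds a suitable constant, the difference $f$ obtained by removing this prefix
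satisfies $|f|+|\partial f|\geq c'/2$, by \eqref{E:transv}. As its second derivatives are bounded, $|f|\leq\eta$ only on a subset
of $B_1$ of measure $O(\eta^2)$. So $|y_{w,\alpha}-y_{v,\alpha}|\leq2\rho$ only on a set of measure $O(\rho^2r_1^{-2i})$. The
proportion of such pairs is at most $|\mathcal{T}|^{-i}$, and $\sum_i(|\mathcal{T}|r_1^2)^{-i}<\infty$. The proportion of the
remaining pairs is $O(|\mathcal{T}|^{-n})=O(\rho^2)$.

By two applications of Fatou's lemma there is $\lambda_2\in E\cap B_1$ with
\[
 \liminf_{J\to\infty}\ \liminf_{n\to\infty}\ \frac1J\sum\nolimits_{j\leq J}I_n(\alpha_j,\lambda_2)\,<\,\infty.
\]
From now on everything is evaluated at $\lambda_2$. There is $C_1$ such that, for arbitrarily large $J$, there are
arbitrarily large $n$ for which
\begin{equation}\label{E:half}
 I_n(\alpha_j,\lambda_2)\leq C_1\quad\text{for at least half of the indices }j\leq J.
\end{equation}

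By the ergodic theorem there are a number $\chi\leq-\log r_1$ and a covector $\xi$ such that at least half of the words $w$ of length $n$
satisfy
\[
 \log|\phi_w'|=-n\chi+o(n),\qquad\partial\log\phi_w'=n\xi+o(n)\quad\text{on }\Db.
\]
We use only these words. Divide the plane into squares of side $\rho$, and say that a square {\em carries} $\alpha$ if it
contains a point $y_{w,\alpha}$. If $I_n(\alpha,\lambda_2)\leq C_1$, the Cauchy--Schwarz inequality shows that at least
$\rho^{-2}/4C_1$ squares carry $\alpha$.

With each such square associate a map $\psi:=\phi_{w,\alpha}\circ\phi_1^l$, where $y_{w,\alpha}$ lies in the square and $l$ is chosen so
that $|a_1|\rho\leq|\psi'(z_1)|\leq\rho$. Then $\psi(z_1)=y_{w,\alpha}$, and
\[
 l\,\ell_1=n\big(b-\chi-\alpha\ell_2-\alpha^2\ell_3-\alpha^3\ell_4\big)+o(n),
\]
which is positive for large $n$. By \eqref{E:add}, we have on $\Db$:
\begin{equation}\label{E:type}
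 \partial\log\psi'=nT(\alpha)+o(n),\qquad T(\alpha):=v_1+\alpha v_2+\alpha^2v_3+\alpha^3v_4,
\end{equation}
where $v_1$ is independent of $\alpha$ and $v_i:=\xi_i-(\ell_i/\ell_1)\xi_1$ for $i=2,3,4$. These three covectors are linearly
independent. Hence the values of $T$ at any four distinct points are affinely independent.
\medskip

\noindent{\bf Step 4.} {\em The final subsystem.}
\smallskip

Let $Q$ be a large integer. The positive constants $c_1,c_2,c_3$ below, and those implicit in $\asymp$, do not depend on $Q$.

First use Step~3 with one value of $\alpha$ and one large value $n'$ of $n$, and put $\rho':=\rho_{n'}$. Keeping a fixed proportion of
the squares, we obtain a set $\mathcal{H}$ of at least $c_1\rho'^{-2}$ maps $\eta$ with $|\eta'|\asymp\rho'$ on $\Db$, whose images $\eta(\Db)$ are at
mutual distances at least $\rho'$. We take $n'$ so large that $|\mathcal{H}|\geq4Q^4$ and $\rho'\leq1/Q$.

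Next let $J$, and then $n$, be large and satisfy \eqref{E:half}. Only $O(\rho^{-2})$ squares meet $\dee$. So at least $c_2\rho^{-2}$
squares each carry at least $c_2J$ of the numbers $\alpha_1,\dots,\alpha_J$. After decreasing $c_2$, we may assume that these squares
are so far apart that sets $\psi(\Db)$ associated with different squares are disjoint.

Fix one of these squares, with centre $y_0$. The maps $f:=(\psi-y_0)/\rho$ belong to a fixed compact family of univalent
maps, and they are uniformly bi-Lipschitz on $\Db$. If $J$ is large in terms of $Q$ and $\rho'$, the pigeonhole principle
gives $Q$ maps $\psi_1,\dots,\psi_Q$, with distinct values $\alpha^{(1)},\dots,\alpha^{(Q)}$ of $\alpha$, for which $f_1,\dots,f_Q$ differ by
at most $c_3\rho'$ on $\Db$. We choose $c_3$ so small that the sets
\[
 Y_\eta:=\bigcup\nolimits_{a\leq Q}f_a(\eta(\Db)),\qquad\eta\in\mathcal{H},
\]
are at mutual distances at least $c_3\rho'$.

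Integrate the identity $\partial\psi_a'=\psi_a'\,\partial\log\psi_a'$ in $z$ and use \eqref{E:type}. Recall also that the differentials
$\partial\pi_\omega$ are uniformly bounded. We find covectors $e_a$ such that, for every infinite word $\omega$ in $\Phi$,
\begin{equation}\label{E:velocity}
 \frac1{n\rho}\,\partial\big(\psi_a(\pi_\omega)\big)=V_a\big(f_a(\pi_\omega)\big)+o(1),\qquad V_a(y):=e_a+y\,T(\alpha^{(a)}).
\end{equation}
For fixed $J$, the error tends to $0$ as $n\to\infty$, uniformly in the square and in $\omega$.

Let $\beta>0$. Call $y\in\C$ {\em bad for a pair} $a_1,a_2$ of distinct indices if $|V_{a_2}(y)-V_{a_1}(y)|\leq\beta$. Call it
{\em bad for a quadruple} $a_1,\dots,a_4$ of distinct indices if the matrix with rows $V_{a_i}(y)-V_{a_1}(y)$, $i=2,3,4$, is within
$\beta$ of a matrix of rank at most $1$. Suppose that $y$ and $y'$ are bad for the same quadruple. The difference of the two
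matrices is then within $2\beta$ of a matrix of rank at most $2$. It equals $y-y'$ times the matrix with rows
$T(\alpha^{(a_i)})-T(\alpha^{(a_1)})$, which has rank $3$. Hence $|y-y'|\leq C\beta$, where $C$ depends on $J$ but not on $n$ or
the $e_a$. The same bound holds for pairs.

Choose $\beta$ with $C\beta<c_3\rho'$. Then the points that are bad for a given pair or quadruple meet at most one $Y_\eta$. Discard
every $\eta$ for which $Y_\eta$ contains a bad point. At most $2Q^4$ maps are discarded, so at least half of $\mathcal{H}$
remains. Finally take $n$ so large that the error in \eqref{E:velocity} is less than $\beta/10$.

Let $(\theta_i)_{i\in I}$ consist of the maps $\psi_a\circ\eta$, for all the chosen squares, all $a\leq Q$, and all $\eta$ retained for the
square in question. Put $r:=\rho\rho'\leq1/Q$. Then $|\theta_i'|\asymp r$ and $|I|\geq\frac12c_1c_2Qr^{-2}$. So condition $(a)$ of
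Proposition~\ref{P:key} holds with a constant $K$ independent of $Q$. Two sets $\theta_i(\Db)$ can meet only if they come
from the same square and the same $\eta$, which gives $(b)$. If the points $\pi_{\omega^a}$ in $(c)$ coincide, then the arguments
of the $V_a$ in \eqref{E:velocity} are one and the same point of a retained $Y_\eta$. This point is not bad, which gives $(c)$.

Taking $Q\geq Q_0(K)$, we conclude that the covering property holds for almost every parameter near $\lambda_2\in E$. This
contradiction proves Theorem~\ref{T:ifs}.\qed

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

We must verify (H1) and (H2) for suitable branch systems.

\subsection{Two properties of typical generators}
Call $\g$ {\em free} if each $g_j$ has $2d_j-2$ distinct critical points and if the map $(w,c)\mapsto g_w(c)$ is injective.
Here $w=(j_1,\dots,j_n)$ ranges over non-empty words and $c$ over the critical points of $g_{j_n}$.

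The critical values of $g_w$ are the points $g_{w'}(c)$ with $w'$ a prefix of $w$. If $\g$ is free, it follows that no
critical value of any $g_w$ is a critical point of a generator or a fixed point of an element of the semigroup.

\begin{lemma}\label{L:free}
Almost every $\g\in\Par$ is free.
\end{lemma}
\begin{proof}
The tuples with simple critical points form a connected open set of full measure. In it, each pair of words defines an
analytic subset on which a coincidence occurs. So it suffices to find one free tuple.

Choose $f_j\in\Rat_{d_j}$ with $2d_j-2$ distinct finite critical values. Choose distinct $t_1,\dots,t_N\in\C$ such that, for each $j$,
the values $f_j(t_1),\dots,f_j(t_N)$ are finite, distinct and not critical values of $f_j$. Let $U_l$ be small disjoint
discs about the $t_l$, and let $U$ be their union. Then $f_j$ is bounded and injective on $U$, and $f_j(U)$ contains no critical value of $f_j$.
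For small $\eps$, the map $g_j:=t_j+\eps f_j$ sends $U$ injectively into $U_j$ and has its critical values in
$U_j\setminus g_j(U)$. The point $g_w(c)$ lies in $U_{j_1}$, so it determines $j_1$. It lies in $g_{j_1}(U)$ exactly when $n\geq2$,
and then it determines $g_{(j_2,\dots,j_n)}(c)$. By induction it determines $(w,c)$.
\end{proof}

\begin{lemma}\label{L:mult}
For almost every $\g\in\Par$ there are four elements of the semigroup, of degree at least $2$, with repelling fixed points whose
multipliers have linearly independent differentials at $\g$.
\end{lemma}
\begin{proof}
Let $q$ be a large prime. We consider the cycles of exact period $q$ of $g_1$ and of $g_1\circ g_2$, first at the tuple
$(z^{d_1},\dots,z^{d_N})$. Perturb it by setting
\[
 g_1=z^{d_1}\,\frac{1+t_1/z}{1-t_2z},\qquad g_2=z^{d_2}\,\frac{1+t_3/z}{1-t_4z}.
\]
In the coordinate $x=\log z$, the map $g_1$ is $x\mapsto d_1x+t_1e^{-x}+t_2e^x+O(|t|^2)$. So, for a cycle on the unit circle whose points
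have sum $\Sigma$, the logarithm of the multiplier has differential $(\Sigma\,dt_2-\overline{\Sigma}\,dt_1)/d_1$ at $t=0$. For a cycle of
$g_1\circ g_2$, the corresponding differential in the directions $t_3,t_4$ is $(\Sigma\,dt_4-\overline{\Sigma}\,dt_3)/d_2$.

For $d\geq2$, take the cycle of $z^d$ through $\exp(2\pi i/(d^q-1))$. As $q\to\infty$ we have ${\rm Re}\,\Sigma\to\infty$ and
${\rm Im}\,\Sigma\to\sum_{l\geq1}\sin(2\pi/d^l)>0$. Thus $\Sigma^2\neq\overline{\Sigma}^2$, so this cycle and its complex conjugate give
independent differentials. Taking $d=d_1$ and $d=d_1d_2$, we obtain four independent differentials.

The tuples for which the $q$-th iterates of $g_1$ and $g_1\circ g_2$ have only simple fixed points form a connected open set of
full measure. We have shown that the locus in it where the differentials of the multipliers of all the $q$-cycles have rank
at most $3$ is a proper analytic subset. Almost every $\g$ avoids these loci for all large primes $q$. A rational map of degree at least $2$ has only
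finitely many non-repelling cycles, so for a given $\g$ and large $q$ all the $q$-cycles are repelling.
\end{proof}

\subsection{Exponential separation}
As in \cite{BKT}, we distinguish long compositions by their non-linearity. For rational maps this can be done by reading off
critical values.

\begin{lemma}\label{L:sep}
Let $\g$ be free, and let $(w_i,\phi_i)$ be a branch system for $\g$ with $\deg g_{w_i}\geq2$ for all $i$. Then the system is
exponentially separated.
\end{lemma}
\begin{proof}
We identify $W$ with $\dee$ and choose $D$ as in subsection~\ref{SS:fam}. For a sequence $\ii=(i_1,i_2,\dots)$ put
$F_m:=\phi_{i_m}\circ\dots\circ\phi_{i_1}$. The functions $F_m''/F_m'$ converge locally uniformly, at a geometric rate independent of $\ii$.
Hence $(F_m-F_m(0))/F_m'(0)$ converges to a univalent function $\Theta_{\ii}$, which depends continuously on $\ii$. We have
$\Theta_{\sigma^m\ii}\circ F_m=A_m\circ\Theta_{\ii}$, where $A_m$ is affine and $A_m'\to0$. So the maps $P_{\ii}:=\Theta_{\ii}^{-1}$, with values in
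$W\subset\pro$, satisfy
\begin{equation}\label{E:poincare}
 P_{\ii}=g_{w_{i_1}}\circ\dots\circ g_{w_{i_m}}\circ P_{\sigma^m\ii}\circ A_m.
\end{equation}
By Koebe's theorem, $P_{\sigma^m\ii}\circ A_m$ is defined and univalent on discs about $0$ whose radii tend to $\infty$. Thus
\eqref{E:poincare} extends $P_{\ii}$ to a meromorphic function on $\C$.

The critical values of $P_{\ii}$ are exactly the points $g_{w'}(c)$ with $w'$ a prefix of the infinite word $w_{i_1}w_{i_2}\cdots$.
One inclusion follows from the univalence just noted. For the other, write $P_{\ii}=g_{w'}\circ g_{w''}\circ P$ with
$\deg g_{w''}\geq3$ and $P$ non-constant and meromorphic on $\C$. As $c$ is not a critical value of $g_{w''}$, it has at least three preimages.
By Picard's theorem, $P$ takes one of these values.
\smallskip

\noindent{\bf Claim.} If $\Theta_{\ii}=\Theta_{\jj}$, then $i_1=j_1$.
\smallskip

The functions $P_{\ii}=P_{\jj}$ have the same critical values. Since $\g$ is free and each $w_i$ contains a generator of degree at least
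$2$, the two infinite words agree. In particular $w_{i_1}=w_{j_1}=:w$. By \eqref{E:poincare} with $m=1$,
\[
 g_w\circ P=g_w\circ\widetilde P,\qquad\text{where}\quad P\circ\Theta_{\ii}=\phi_{i_1},\quad\widetilde P\circ\Theta_{\ii}=\phi_{j_1},
\]
and $P,\widetilde P$ are affine reparametrisations of $P_{\sigma\ii},P_{\sigma\jj}$. Let $x$ be a critical point of $P$, with
$P(x)=g_{w'}(c)$. By freeness, $g_{ww'}(c)$ is not a critical value of $g_w$. So $x$ is a critical point of $\widetilde P$ too, and
$\widetilde P(x)=g_{w''}(c')$ with $g_{ww''}(c')=g_{ww'}(c)$. Freeness now gives $\widetilde P(x)=P(x)$. As $g_w$ is injective near this
point, $P=\widetilde P$. Hence $\phi_{i_1}=\phi_{j_1}$, and the claim follows.\hfill$\blacktriangleleft$
\smallskip

Put $N_{\ii}:=\Theta_{\ii}''/\Theta_{\ii}'$. By the claim, the differences $N_{\ii}-N_{\jj}$ with $i_1\neq j_1$ form a compact family of
non-zero holomorphic functions. So there are $l$ and $c_0>0$ such that their $l$-jets have norm at least $c_0$ at every point of $\Db$.

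Let $u\neq v$ be words of length $m$, and put $\epsilon:=\sup_{|z|\leq1/2}|\phi_u-\phi_v|$. Write $u=u'e$ and $v=v'e$, where $e$ is
the longest common suffix. Put $F:=\phi_1^{m_0}\circ\phi_{u'}$ and $G:=\phi_1^{m_0}\circ\phi_{v'}$. The innermost letters of $F$ and $G$
differ. If the constant $m_0$ is large, the $l$-jet of $F''/F'-G''/G'$ at $\phi_e(0)$ therefore has norm at least $c_0/2$. On the other hand,
$|F-G|\leq C\epsilon$ on a disc of radius $C^{-m}$ about $\phi_e(0)$, and $|F'|,|G'|\geq C^{-m}$ there. By Cauchy's estimates, the same jet
has norm at most $C_1^m\epsilon$ for a constant $C_1$. So $\epsilon\geq c_0C_1^{-m}/2$.
\end{proof}

\subsection{Completing the proof}
\begin{proof}[The proof of Theorem~\ref{T:main}]
Let $\mathscr{O}$ be the set of $\g$ with $\delta(\g)>2$ that admit a branch system with the covering property. It is open. The
attractor of a branch system lies in $\jul(\g)$, because repelling fixed points of elements of the semigroup are dense in it.
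This proves $(a)$ for $\g\in\mathscr{O}$. If an open set meets $\jul(\g)$, then by Montel's theorem its image under some $g_w$ meets the
disc in $(a)$. As $g_w^{-1}(\jul(\g))\subset\jul(\g)$, we get $(b)$.

Let $\g$ be free, satisfy the conclusion of Lemma~\ref{L:mult}, and have $\delta(\g)>2$. By the Lindel\"of property, it remains to show
that almost every tuple near $\g$ lies in $\mathscr{O}$. Take a branch system $(\phi_i)$ on a domain $W$ with $s>2$, and let $z_0$ be
the fixed point of $\phi_1$. Let $p_1,\dots,p_4$ be the fixed points given by Lemma~\ref{L:mult}. For each $p_i$ let $\eta_i$ be the
local inverse, fixing $p_i$, of the corresponding element of the semigroup. It is defined on a small disc $U_i$ about $p_i$.

We use the following remark. If $p$ is a fixed point of an element of the semigroup and $U$ is an open set meeting $\jul(\g)$, then some
$g_w$ has a local inverse at $p$ with values in $U$. Indeed, $p$ is not a critical value of any $g_w$. So it has at least four
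preimages under $g_1\circ g_1$, and by Montel's theorem one of them lies in an image of $U$.

The set $\jul(\g)$ is perfect \cite{HM}. So the remark gives an inverse branch $\beta_i$ at $p_i$ with values in $W\setminus\{z_0\}$. It
also gives an inverse branch at $z_0$ with values in $U_i$. Composing the latter with a high power of $\phi_1$, we get an inverse
branch $\gamma_i:W\to U_i$ with relatively compact image. For large $l$, the maps
\[
 \psi_i:=\beta_i\circ\eta_i^{\,l}\circ\gamma_i,\qquad i=1,\dots,4,
\]
are inverse branches of elements of degree at least $2$, and $\psi_i(W)\Subset W\setminus\{z_0\}$. After shrinking $W$ slightly, all these maps
depend holomorphically on the tuple, on a neighbourhood of $\g$ that does not depend on $l$. There the modulus of the multiplier of $\psi_i$ is
comparable to $|\eta_i'(p_i)|^l$. Hence its logarithm has differential $l\,\partial\log\eta_i'(p_i)+O(1)$. We fix $l$ so large that these four
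differentials are independent.

For large $m$, the maps $\phi_u\circ\psi_1$ with $|u|=m$ form a branch system with $s>2$. One of them, $\phi_1^m\circ\psi_1$, has its fixed point so
close to $z_0$ that it differs from that of $\psi_1$. Replace this system by the system of all its words of a suitable length, and each
$\psi_i$ by a suitable power, so that all the underlying words in the generators have the same length. The union of these maps, with any repetitions removed, is a
branch system $\Phi$ with $s(\Phi)>2$, all of whose words have degree at least $2$.

On a small neighbourhood of $\g$, the family $\Phi$ has $s>2$, has no common fixed point, and satisfies (H2). It satisfies (H1) by
Lemmas~\ref{L:free} and \ref{L:sep}. Theorem~\ref{T:ifs} completes the proof.
\end{proof}

\section{The proofs of Theorem~\ref{T:dich} and the corollaries}\label{S:cor}

Recall that $\g$ is {\em expanding} if the skew product $(\omega,z)\mapsto(\sigma\omega,g_{\omega_1}(z))$ is uniformly expanding along the fibres on
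its Julia set. The {\em Bowen parameter} $b(\g)$ is the zero of the decreasing function
\[
 P(t)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\ \sum_{g_w(x)=y}\|g_w'(x)\|^{-t},\qquad y\in\jul(\g),
\]
which is the pressure of the skew product for the potential $-t\log\|g_{\omega_1}'\|$.

\begin{result}[Sumi \cite{Su}; Sumi--Urba\'nski \cite{SU1}]\label{R:SU}
For an expanding tuple, $\dim_H\jul(\g)\leq b(\g)$, and the closure of the set of critical values of the maps $g_w$ is disjoint from
$\jul(\g)$. The expanding tuples form an open set, on which $b$ is real-analytic. Locally on this set, the skew products are conjugate on
their Julia sets by H\"older conjugacies that depend holomorphically on $\g$.
\end{result}

\begin{proof}[The proof of Theorem~\ref{T:dich}]
We first check that $\delta=b$. Taking $y$ in the attractor of a branch system shows that $\delta\leq b$. Conversely, let $0<t<b$. Cover
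$\jul(\g)$ by finitely many discs $B_a$, centred on $\jul(\g)$, so small that all inverse branches are defined on $3B_a$. On $2B_a$ these
branches have bounded distortion and contract uniformly. Fix a large $n$. To each inverse branch $\phi$ of a word of length $n$ on $2B_a$ assign an index $a'$
such that $\phi$ maps the centre into $B_{a'}$. Then $\phi(2B_a)\Subset2B_{a'}$. Form the matrix whose $(a,a')$ entry is the sum of
$\inf\|\phi'\|^t$ over these branches. Since $P(t)>0$, its row sums are at least $2$ if $n$ is large. Hence some power of the matrix has a
diagonal entry greater than $1$. The compositions contributing to this entry form a branch system with $s\geq t$. So $\delta\geq b$.

By Theorem~\ref{T:main} and Result~\ref{R:SU}, it remains to show that $\{b=2\}$ has measure zero. If not, then by analyticity $b=2$ on a
ball about some $\g_0$. We may assume that $\infty\notin\jul(\g)$ on this ball, and we identify the skew products by the conjugacies. Let $\nu$ be the
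equilibrium state for $-2\log|g_{\omega_1}'|$ at $\g_0$, and let $h(\nu)$ be its entropy. The function
\[
 \g\longmapsto h(\nu)-2\int\log|g_{\omega_1}'|\,d\nu
\]
is pluriharmonic. It is non-positive by the variational principle, and it vanishes at $\g_0$. So it vanishes identically, and $\nu$ is the
equilibrium state for every $\g$ in the ball. H\"older potentials with the same pressure and the same equilibrium state are cohomologous
\cite{PU}. Hence the multipliers of all repelling fixed points have constant modulus on the ball. This contradicts Lemma~\ref{L:mult}.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:degree}]
Put $d:=d_1+\dots+d_N$. In proving the equidistribution of repelling fixed points, Bharali and Sridharan \cite[Section~4.2]{BS} construct a
domain $W$ biholomorphic to $\dee$ with the following property: for all large $n$, at least $d^n/2$ inverse branches of $\varGamma^{\circ n}$,
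counted with multiplicity, map $W$ onto relatively compact subsets of $W$. These form a branch system. Its attractor lies in $\jul(\g)$, which is
backward invariant. So the spherical derivative of each branch is at least $M(\g)^{-n}$ on the attractor. Hence
$s\geq\log(d^n/2)/(n\log M(\g))$, and so $\delta(\g)\geq\log d/\log M(\g)>2$. Now apply Theorem~\ref{T:main}.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:selfsim}]
Locally in the parameters, and where all $a_i\neq0$, a rescaling of the plane turns the maps into a family of systems. It satisfies (H2), and
$s>2$ means that $\sum|a_i|^2>1$. Almost everywhere there is no common fixed point.

The functions $\pi_\omega-\pi_\tau$ with $\omega_1\neq\tau_1$ form a compact family. None of them vanishes identically, as one sees by letting the
$a_i$ tend to $0$. By \cite[Theorem~4.4.5]{Ho}, used as in Lemma~\ref{L:sublevel}, there is locally a $\kappa>0$ such that each of them has modulus
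at most $\eta$ only on a set of measure $O(\eta^\kappa)$. Apply this to $\phi_u(z_1)-\phi_v(z_1)$, where $z_1$ is the fixed point of the first map,
after removing the common prefix of $u$ and $v$. There are at most $m^{2n}$ pairs of words of length $n$, so the Borel--Cantelli lemma gives
exponential separation almost everywhere. Theorem~\ref{T:ifs} now applies.
\end{proof}

\end{document}
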